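\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\wh}{\widehat}
\newcommand{\tm}{\tau_{\max}}
\newcommand{\xm}{\xi_{\max}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Global well-posedness for the two-dimensional Zakharov system with Schr\"odinger data in $H^{1/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Zakharov system on $\R^2$ is globally well-posed in $H^s\times H^l\times H^{l-1}$ for $-\frac12\le l\le0$ and $\frac14\le s<l+1$, provided the mass is below that of the ground state. For wave data in $L^2$ this lowers the known condition $s>\frac9{14}$ to $s\ge\frac14$, below which the local flow cannot be $C^2$. The proof uses an I-method whose multiplier acts on the time frequency. In part of the range we also obtain polynomial bounds for the solution.
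\end{abstract}

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{Z}
\left\{\begin{array}{l}
iu_t+\Delta u=nu,\\
n_{tt}-\Delta n=\Delta|u|^2,\\
(u,n,n_t)(0)=(u_0,n_0,n_1)\in H^s\times H^l\times H^{l-1}
\end{array}\right.
\end{equation}
on $\R^2$, with $u$ complex and $n$ real. Zakharov \cite{Z} derived it for Langmuir waves, $u$ being the envelope of the electric field and $n$ the fluctuation of the ion density. We put $\Lambda=\sqrt{-\Delta}$ and call the data Hamiltonian if $\Lambda^{-1}n_1\in H^l$. The positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ is denoted by $Q$.

On the line, global well-posedness holds for $(s,l)=(0,-\frac12)$ by Colliander, Holmer and Tzirakis \cite{CHT}. In the plane, local well-posedness was obtained for $(\frac12,0)$ by Ginibre, Tsutsumi and Velo \cite{GTV}, and for $(0,-\frac12)$ by Bejenaru, Herr, Holmer and Tataru \cite{BHHT}; see \cite{Sa} for further exponents. By \cite[Theorem 1.3]{BHHT} the flow map cannot be $C^2$ if $l<-\frac12$ or $l>2s-\frac12$.

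Solutions of finite energy with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global \cite{AA,BC}, while blow-up occurs for masses arbitrarily little above that of $Q$ \cite{GM}. Under the same mass condition, and for Hamiltonian data, Fang, Pecher and Zhong \cite{FPZ} proved global well-posedness for $l=0$ and $\frac34<s<1$. Pecher \cite{P} reached $s>\frac23$ and some negative $l$. The best result on $\R^2$ known to us is due to Kishimoto \cite{K}, who assumes $s<1$, $s-1\le l\le0$ and $s>\frac{9+3l}{14+8l}$. These conditions force $s>\frac9{14}$ and $l>-0.302$. On two-dimensional tori, Wang \cite{Wa} has recently reached $s>\frac12$, $l=0$, and has shown that $\frac12$ is the threshold there.

Our result is the following. The spaces $X^{s,b}$ and $Y^{l,b}$ are defined below.

\begin{thm}\label{main}
Let $-\frac12\le l\le0$ and $\frac14\le s<l+1$, and let $b>\frac12$ be close enough to $\frac12$. Suppose that $(u_0,n_0,n_1)\in H^s\times H^l\times H^{l-1}$ and $\|u_0\|_{L^2}<\|Q\|_{L^2}$. Then for every $T>0$ the problem \eqref{Z} has a unique solution
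\[
(u,n,n_t)\in (X^{s,b}\times Y^{l,b}\times Y^{l-1,b})[-T,T]\subset C([-T,T],H^s\times H^l\times H^{l-1}),
\]
and it depends continuously on the data. If the data are Hamiltonian and $\frac14<s<1+\frac32l$, then
\begin{equation}\label{growth}
\|u(t)\|_{H^s}+\|n(t)\|_{H^l}+\|\Lambda^{-1}n_t(t)\|_{H^l}\le C(1+|t|)^{\frac{1-s}{s-1/4}},
\end{equation}
where $C$ depends on $s$, $l$ and the data.
\end{thm}

Both corners $(\frac14,0)$ and $(\frac14,-\frac12)$ are included. In the sense of \cite[Theorem 1.3]{BHHT}, the condition $l\ge-\frac12$ is optimal, and so is $s\ge\frac14$ when $l=0$. The range $0\le s<\frac14$ with $l<0$ remains open. For $l=0$ the exponent in \eqref{growth} is smaller than the exponent $\frac{1-s}{2s-3/2}+$ of \cite{FPZ}; it improves on that of \cite{K} only for $s\le\frac45$.

The results below the energy space quoted above rest on the I-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. The kinetic energy is replaced by $\la f(-\Delta)u,u\ra$, where $f(r)=r$ for $r\le N^2$ and $f$ grows more slowly afterwards. Correction terms are then added, cubic ones in \cite{FPZ,P,K} and also quartic and quintic ones in \cite{Wa}. Each correction produces an error of higher degree.

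The correction in \cite{FPZ} is a divided difference of $f$, and can be read as the term linear in $n$ in the expansion of $f(-\Delta+n)$. Since $(-\Delta+n)u=i\partial_tu$, we work with $f(i\partial_t)$ instead and average over a short time interval. The derivative of the resulting energy is exactly trilinear. If $\lambda^2$ is the size of the energy and $\lambda\ll N^{3/4}$, the part of $u$ with time frequencies $\gtrsim N^2$ can be controlled on intervals of length $1/N$. These may be much longer than the usual time step $\lambda^{-2}$. We find that the energy changes at the rate $N^{-3/4}\lambda^3$, while data in $H^{1/4}\times H^{-1/2}$ have $\lambda=o(N^{3/4})$.

Several related ideas should be mentioned. Time derivatives replace space derivatives in the higher order energies of \cite{PTV}. Weights in the time frequency occur in the local theory of \cite{CHN}. Controlling high frequencies beyond the local time scale is the idea of Dodson's long-time Strichartz estimates \cite{D}. The deepest estimate we use is the trilinear inequality of \cite{BHHT}.

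Section 2 contains the nonlinear estimates and the local theory. Section 3 treats the modified energy, and Section 4 completes the proof by a downward induction on $N$.

\medskip
We now fix the notation. The space-time Fourier transform is unitary and is chosen so that $D=i\partial_t$ has the symbol $\tau$. We write $\zeta=(\tau,\xi)$ and $\sigma=\tau-|\xi|^2$, and we identify Fourier multipliers with their symbols. The function with Fourier transform $|\hat u|$ is denoted by $u^*$, and $\la u,v\ra=\iint u\bar v\,dx\,dt$. For $0<\delta\le1$ and $k\in\R$ let
\[
\|u\|_{X^k_\delta}=\delta^{-1/2}\|\la\delta\sigma\ra^k\hat u\|_{L^2},\qquad \|u\|_0=\delta^{-1/2}\|u\|_{L^2_{t,x}} .
\]
Replacing $\sigma$ by $\tau-|\xi|$ defines $Y^k_{+,\delta}$, and replacing it by $|\tau|-|\xi|$ defines $Y^k_\delta$. The index $\delta$ is usually omitted. Norms on a time interval are infima over extensions. The spaces $X^{s,b}$ and $Y^{l,b}$ have the norms $\|\la\xi\ra^su\|_{X^b_1}$ and $\|\la\xi\ra^ln\|_{Y^b_1}$. Throughout,
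\[
b=\tfrac12+\eta,\qquad b'=\tfrac12-\eta,\qquad 0<\eta\le\tfrac1{100},\qquad s<l+1-2\eta,
\]
and implicit constants may depend on $s,l,\eta$. The sign $\int_*$ means integration over $\zeta_2=\zeta_0+\zeta_1$, and an index $j\in\{0,1,2\}$ on a symbol means evaluation at $\zeta_j$. We put
\[
\cT(n,u_1,u_2)=\int_*|\hat n(\zeta_0)\hat u_1(\zeta_1)\hat u_2(\zeta_2)| .
\]
Note that $\delta\|F\|_{X^{-b'}}=\sup\{|\la F,z\ra|:\|z\|_{X^{b'}}\le1\}$, and likewise for $Y$.

\begin{prop}\label{facts}
The following statements hold uniformly in $0<\delta\le1$. Here $I$ is an interval with $|I|\ls\delta$, and $L,L_0,L_1\ge1$.
\begin{enumerate}
\item The norms of $X^b$ and $Y^b$ control that of $L^\infty_tL^2_x$. We have $\|e^{it\Delta}g\|_{X^b(I)}\ls\|g\|_{L^2}$. If $(D+\Delta)u=F$ on $I$ and $a\in I$, then
\[
\|u-e^{i(t-a)\Delta}u(a)\|_{X^b(I)}\ls\delta\|F\|_{X^{-b'}} .
\]
The same holds for $D-\Lambda$ and $Y_+$.

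\item Multiplication by $\psi((t-a)/\delta)$, with $\psi\in C_0^\infty$, is bounded on $X^b$. Moreover
\[
\|u\|_{X^b(I)}\ls\sup_{a\in I}\|u\|_{X^b[a-\delta,a+\delta]},\qquad
\|u\|_{X^b_\delta(I)}\ls\|u\|_{X^b_{\delta'}(I)}\quad\text{if }\delta\le2\delta' .
\]
The same holds for $Y_+$.

\item We have $\|u\|_{L^4_{t,x}}\ls\|u\|_{X^b}$. If $|\sigma|\le L$ on the support of $\hat u$, then $\|u\|_{L^4_{t,x}}\ls L^{1/2}\|u\|_{L^2}$. Also
\begin{equation}\label{L2L4}
\|u\|_{L^2_tL^4_x}\ls\|u\|_{L^2}^{3/4}\|(D+\Delta)u\|_{L^2}^{1/4}.
\end{equation}

\item If $||\tau|-|\xi||\le L_0$ on the support of $\hat n$ and $|\sigma|\le L_1$ on that of $\hat u$, then
\begin{equation}\label{bil}
\|nu\|_{L^2}\ls(L_0L_1)^{1/2}\|n\|_{L^2}\|u\|_{L^2}.
\end{equation}
If in addition the spatial frequencies of $n$ lie in a square of side $R\ge1$, and those of $u$ have size $R'\gtrsim R$, then a factor $(R/R')^{1/2}$ is gained.

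\item We have
\begin{equation}\label{tri}
\cT(n,u_1,u_2)\ls\delta^{1/4}\|\la\xi\ra^{-1/2}n\|_{Y^{b'}}\|u_1\|_{X^{b'}}\|u_2\|_{X^{b'}} .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Since $\|u\|_{X^b}=\|e^{-i\delta t\Delta}u(\delta t)\|_{H^b_tL^2_x}$, items 1 and 2 are standard properties of $H^b(\R)$ for $\frac12<b<1$; cf.\ \cite{GTV}.

Item 3 is the Strichartz estimate. For \eqref{L2L4}, note that on an interval of length $r$ it gives $\|u\|_{L^2L^4}\ls r^{-1/4}\|u\|_{L^2}+r^{3/4}\|(D+\Delta)u\|_{L^2}$. Sum the squares over a partition of $\R$ and optimize in $r$.

By Cauchy--Schwarz, \eqref{bil} follows if the set $\{\xi_1:||\xi_1|^2\pm|\xi-\xi_1|-\tau|\le L\}$ has area $O(L)$. This is clear in polar coordinates, because the radial derivative of $|\xi_1|^2\pm|\xi-\xi_1|$ is at least $|\xi_1|$ when $|\xi_1|\ge1$. The refinement is \cite[Proposition 4.3(ii)]{BHHT}.

Finally, \cite[Proposition 4.2]{BHHT} bounds $\cT$ by the product of the norms
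\[
\Big(\sum_M\Big(\sum_LL^{5/12}\|g_{M,L}\|_{L^2}\Big)^2\Big)^{1/2},\qquad g=\la\xi\ra^{-1/2}n,\ u_1,\ u_2 .
\]
Here $g_{M,L}$ is the piece of $g$ with dyadic frequency $M\ge1$ and dyadic modulation $L\ge1$, and either half of the cone may be used for $n$. Since $b'>\frac5{12}$, Cauchy--Schwarz in $L$ bounds each of these norms by $C\delta^{1/12}$ times the corresponding norm in \eqref{tri}.
\end{proof}

We shall also need Weinstein's inequality \cite{We},
\begin{equation}\label{GN}
\|g\|_{L^4}^4\le2\|Q\|_{L^2}^{-2}\|g\|_{L^2}^2\|\nabla g\|_{L^2}^2 .
\end{equation}

\section{Local existence}

As in \cite{GM}, we split $n_1=\Lambda p_0+h$ with real $p_0\in H^l$ and $h\in L^2$. We take $\hat h$ supported in $|\xi|\le1$, and $h=0$ for Hamiltonian data. With $n_+=n+i\Lambda^{-1}(n_t-h)$, the system \eqref{Z} becomes
\begin{equation}\label{Z1}
(D+\Delta)u=nu,\qquad (D-\Lambda)n_+=\Lambda|u|^2+ih,\qquad n=\Re n_+,
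\end{equation}
with $n_+(0)=n_0+ip_0$. In particular
\begin{equation}\label{nt}
n_t=\Lambda\Im n_++h .
\end{equation}
Smooth solutions conserve $\|u\|_{L^2}$, and their energy satisfies
\begin{equation}\label{H}
H=\|\nabla u\|_{L^2}^2+\tfrac12\|n_+\|_{L^2}^2+\int n|u|^2dx,\qquad \frac{dH}{dt}=\int h(n+|u|^2)\,dx .
\end{equation}

For dyadic $N\ge1$ we introduce
\[
K=N^{3/2},\quad \kappa=\max(N,|\xi|),\quad \omega^{(s)}=N^{1-s}\kappa^s,\quad \omega=\omega^{(1/4)},\quad J=\min\big(1,(|\xi|/K)^l\big).
\]
As functions of $|\xi|$, $J$ is nonincreasing and $\kappa J^2$ is nondecreasing. We shall use
\begin{equation}\label{J}
J^{-2}\le\max(1,|\xi|/K)\le\kappa/N,\qquad \|\kappa^{-2}J^{-1}\|_{L^2(\R^2)}\ls N^{-1}.
\end{equation}

\begin{lem}\label{nonlin}
Let $0<\delta\le1/N$ and $\vartheta=N^{-1}\big((\delta N^2)^{1/4}+(\delta N^2)^\eta\big)$. Then
\begin{equation}\label{estW}
\cT(\Lambda n,u_1,u_2)\ls N^{-1}\vartheta\,\|n\|_{Y^{b'}}\|\omega u_1\|_{X^b}\|\omega u_2\|_{X^b}.
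\end{equation}
If $N=1$, or if $\hat u_1$ and $\hat u_2$ are supported in $|\tau|\ge N^2/4$, then also
\begin{equation}\label{estS}
\cT(n,u_1,\omega^{(s)}u_2)\ls\vartheta\,\|Jn\|_{Y^b}\|\omega^{(s)}u_1\|_{X^b}\|u_2\|_{X^{b'}} .
\end{equation}
\end{lem}

\begin{proof}
Consider first the region $|\xi_2|\ge8\kappa_1$, $|\xi_2|\sim R$. Here $|\xi_0|\sim R$, and
\[
|\sigma_2-\sigma_1-(\tau_0\mp|\xi_0|)|=\big||\xi_1|^2-|\xi_2|^2\pm|\xi_0|\big|\gtrsim R^2 .
\]
Decompose the three modulations into dyadic blocks $L_j\ge\delta^{-1}$, the first block containing all smaller values. Then $L_{\max}\gtrsim R^2$. Put the factor with the largest modulation in $L^2$, and apply item 3 or 4 of Proposition \ref{facts} to the other two. This gives $(L_0L_1L_2)^{1/2}L_{\max}^{-1/2}$ times the product of the $L^2$ norms. We measure two factors with the exponent $b$ and any one factor with $b'$. The region then contributes to $\cT$ with the constant
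\[
\sum_{L\gtrsim R^2}L^{-1/2}(\delta L)^\eta\ls R^{-1}(\delta R^2)^\eta .
\]
The weights add a factor $RN^{-2}(N/R)^{1/4}$ in \eqref{estW}, and at most $(R/N)^{s-l}$ in \eqref{estS}. Both sums over dyadic $R\gtrsim N$ converge and give the asserted bounds.

For \eqref{estW} we may now assume $\kappa_1\sim\kappa_2$, by symmetry. Then $|\xi_0|\ls\la\xi_0\ra^{1/2}N^{-3/2}\omega_1\omega_2$, and \eqref{tri} applies.

For \eqref{estS} we may assume $\kappa_2\ls\kappa_1$, so it suffices to prove
\[
\cT(n,u_1,u_2)\ls\delta^{1/4}N^{-1/2}\|Jn\|_{Y^b}\|u_1\|_{X^{b'}}\|u_2\|_{X^{b'}} .
\]
If $N=1$ or $|\xi_0|>N$, this follows from \eqref{tri} and \eqref{J}. Let therefore $\hat n$ be supported in $|\xi|\le N\le\delta^{-1}$. Then
\[
\|n^*\|_{L^2_xL^\infty_t}\ls\|\hat n\|_{L^1_\tau L^2_\xi}\ls\delta^{-1/2}\|\la\delta\tau\ra^b\hat n\|_{L^2}\ls\|Jn\|_{Y^b}.
\]
Fix $|\tau|\ge N^2/4$, and let $g(x)$ have frequencies in $||\xi|^2-\tau|\le L$. We claim that
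\[
\|g\|_{L^4}\ls L^{3/8}|\tau|^{-1/8}\|g\|_{L^2}.
\]
For $L>|\tau|/2$ this follows from Bernstein's inequality. For $L\le|\tau|/2$, the $L^2\to L^6$ extension theorem for the circle \cite{St} gives $\|g\|_{L^6}\ls L^{1/2}|\tau|^{-1/6}\|g\|_{L^2}$, and we interpolate with $L^2$. Plancherel's theorem in $t$, Minkowski's inequality and $b'>\frac38$ now yield
\[
\|u_j^*\|_{L^4_xL^2_t}\ls N^{-1/4}\sum_{L\ge\delta^{-1}}L^{3/8}\delta^{1/2}(\delta L)^{-b'}\|u_j\|_{X^{b'}}\ls\delta^{1/8}N^{-1/4}\|u_j\|_{X^{b'}} .
\]
H\"older's inequality finishes the proof.
\end{proof}

\begin{prop}\label{LWP}
For $(u_0,n_+(0))\in H^s\times H^l$ the system \eqref{Z1} has a unique solution in $(X^{s,b}\times Y^{l,b})[-\delta,\delta]$, where $\delta>0$ depends only on an upper bound for
\[
\|u_0\|_{H^{1/4}}+\|n_+(0)\|_{H^l}+\|h\|_{L^2}.
\]
The solution is a locally Lipschitz function of $(u_0,n_+(0),h)\in H^s\times H^l\times L^2$.
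\end{prop}

\begin{proof}
Lemma \ref{nonlin} with $N=1$ gives, by duality,
\begin{align*}
\delta\|\la\xi\ra^s(nu)\|_{X^{-b'}}&\ls\delta^\eta\|\la\xi\ra^ln\|_{Y^b}\|\la\xi\ra^su\|_{X^b},\\
\delta\|\Lambda(u_1\bar u_2)\|_{Y_+^{-b'}}&\ls\delta^\eta\|\la\xi\ra^{1/4}u_1\|_{X^b}\|\la\xi\ra^{1/4}u_2\|_{X^b}.
\end{align*}
For $s=\frac14$ the claim follows by contraction, using items 1 and 2 of Proposition \ref{facts}. The first estimate is linear in $u$. It therefore propagates the $H^s$ norm of $u$, and of differences, on an interval whose length depends only on the size of $n$.
\end{proof}

\section{Estimates for the modified energy}

In this section $(u,n_+)\in C^\infty(\R,H^\infty\times H^\infty)$ solves \eqref{Z1}, and $\|u_0\|_{L^2}\le\gamma\|Q\|_{L^2}$ with $\gamma<1$. Let $P$ be the projection onto $|\xi|\le N$ and $P^\perp=1-P$. Put
\[
f(\tau)=\operatorname{sgn}(\tau)\min(|\tau|,N^{3/2}|\tau|^{1/4}),\qquad m(\xi)=f(|\xi|^2)^{1/2}=\min(|\xi|,N^{3/4}|\xi|^{1/4}).
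\]
Thus $m\le\omega$, and $m\sim\omega$ for $|\xi|\ge N/4$. The divided difference $q(\tau,\tau')=\frac{f(\tau)-f(\tau')}{\tau-\tau'}$ satisfies
\begin{equation}\label{q}
q=1\ \text{ if }|\tau|,|\tau'|\le N^2,\qquad 0\le q\ls\Big(\frac{N^2}{\max(N^2,|\tau|,|\tau'|)}\Big)^{3/4}.
\end{equation}
At a fixed time we use the quantities
\[
\mu_N^2=\|mu\|_{L^2}^2+\|Jn_+\|_{L^2}^2,\qquad H_N=\|mu\|_{L^2}^2+\tfrac12\|Jn_+\|_{L^2}^2+\int n|Pu|^2dx .
\]
For $N\ge4$ we may replace $n$ by $Jn$ in the integral. By \eqref{GN}, its modulus is at most $\gamma$ times the sum of the other two terms. Hence
\begin{equation}\label{coer}
\tfrac12(1-\gamma)\mu_N^2\le H_N\le2\mu_N^2 .
\end{equation}

For a function $\psi$ on $\R$ we write $\psi_a(t)=\psi((t-a)/\delta)$. We fix a real $\phi\in C_0^\infty(-1,1)$ with $\int\phi^2=1$.

\begin{defn}
The modified energy at time $a$ and scale $\delta$ is
\[
E_\delta(a)=\delta^{-1}\la f(D)(\phi_au),\phi_au\ra+\tfrac12\|\phi_aJn_+\|_0^2 .
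\]
\end{defn}

Only two scales are used:
\[
\delta_0=N^{-9/5},\qquad\delta_1=N^{-1}.
\]
The scale $\delta_1$ gives the good conservation law, and $\delta_0$ links averages to values at a fixed time. In the rest of the section $\delta\in\{\delta_0,\delta_1\}$, and we assume
\begin{equation}\label{hyp}
1+\|h\|_{L^2}\le\lambda\le\varepsilon N^{3/4},\qquad
\sup_{I_a}\mu_N+\|Jn_+\|_{Y^b_{+,\delta_1}(I_a)}\le\lambda,
\end{equation}
where $I_a=[a-3\delta_1,a+3\delta_1]$ and $\varepsilon>0$ is a small constant. In particular $N$ is large. We shall prove three propositions.

\begin{prop}[Short times]\label{short}
Under \eqref{hyp} we have $|\mu_N(t)-\mu_N(a)|\ls N^{-1/25}\lambda$ for $|t-a|\le\delta_0$, and
\[
\|Jn_+\|_{Y^b_{+,\delta_1}[a-\delta_1,a+\delta_1]}\ls\mu_N(a)+N^{-1/25}\lambda .
\]
\end{prop}

\begin{prop}[Difference of the energies]\label{diff}
Under \eqref{hyp} we have
\[
\Big|E_\delta(a)-\delta^{-1}\int\phi_a^2H_N\,dt\Big|\ls N^{-1/10}\lambda^2 .
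\]
\end{prop}

\begin{prop}[Almost conservation law]\label{acl}
Under \eqref{hyp} we have
\[
|E_{\delta_1}'(a)|\ls N^{-3/4}\lambda^3+\lambda\|h\|_{L^2},\qquad |E_{\delta_0}'(a)|\ls N^{9/10}\lambda^2 .
\]
\end{prop}

The proofs depend on two lemmas. Low time frequencies will be measured in the norm
\[
\|v\|_\cB=\delta^{-1/2}\|v^*\|_{L^2_tL^\infty_x}+N^{-1}\|J\Delta P^\perp v\|_0 .
\]
By \eqref{J} and Cauchy--Schwarz in $\xi$,
\begin{equation}\label{Bhigh}
\|P^\perp v\|_\cB\ls N^{-1}\|J\Delta P^\perp v\|_0 .
\end{equation}

\begin{lem}\label{prod}
For arbitrary functions $g,v,w$ we have
\begin{gather}
\|J(g^*w^*)\|_0\ls(\delta N^2)^{-1/2}\|Jg\|_{Y^b}\|\omega w\|_{X^b},\label{prodw}\\
\delta^{-1/2}\Big\|\int J_2\Big(1+\frac{\kappa_0}{\kappa_2}\Big)|\hat g(\zeta_0)\hat v(\zeta_1)|\,d\zeta_1\Big\|_{L^2_{\zeta_2}}\ls\|Jg\|_{Y^b}\|v\|_\cB,\label{prodv}
\end{gather}
where $\zeta_0=\zeta_2-\zeta_1$.
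\end{lem}

\begin{proof}
Case 1. $\kappa_0\le8\kappa_2$. Then $J_2\ls J_0$. We obtain \eqref{prodw} from \eqref{bil} and $\omega\ge N$. We obtain \eqref{prodv} from H\"older's inequality with $Jg^*\in L^\infty_tL^2_x$.

Case 2. $\kappa_0>8\kappa_2$. Then $|\xi_0|\sim|\xi_1|>N$. For \eqref{prodw} let $\kappa_2\sim R$ and $|\xi_1|\sim R'$. Decompose $\xi_0$ and $\xi_1$ into squares of side $R$, each of which interacts with $O(1)$ others. The gain $(R/R')^{1/2}$ in item 4 of Proposition \ref{facts} compensates $J_2/J_0\ls(R'/R)^{1/2}$. The remaining dyadic sum is
\[
\sum_{N\le R\le R'}N^{-3/4}R'^{-1/4}\ls N^{-1}.
\]
In \eqref{prodv} the multiplier is $\ls\kappa_2^{-2}J_2^{-1}\cdot J_0\cdot J_1|\xi_1|^2$, because $\kappa_0J_0^2\ge\kappa_2J_2^2$. We estimate the product of $Jg^*$ and $J\Delta P^\perp v^*$ in $L^2_tL^1_x$. This bounds its Fourier transform in $L^\infty_\xi L^2_\tau$, and \eqref{J} gives the claim.
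\end{proof}

Let $\chi(\tau)$ be a fixed smooth function of $\tau/N^2$ with values in $[0,1]$, equal to $1$ for $|\tau|\le N^2/4$ and to $0$ for $|\tau|\ge N^2/2$. Given a real $\psi\in C_0^\infty(-2,2)$, we put
\[
U=\psi_au,\qquad\tilde U=(\psi')_au,\qquad v=\chi(D)U,\qquad w=U-v,
\]
and
\[
F=(D+\Delta)U=nU+i\delta^{-1}\tilde U .
\]
Only finitely many $\psi$ will occur, so the constants and $\varepsilon$ may depend on $\psi$. We also set
\[
\beta=\lambda\log(2+\lambda^{-1}\delta^{-1/2}),\qquad\Gamma=\beta+(\delta N)^{-1}.
\]
Note that
\[
\lambda\ls\beta\ls\lambda\log N,\qquad\Gamma\ls N^{4/5},\qquad\vartheta\ls\delta^{1/4}N^{-1/2}\le N^{-3/4}.
\]

\begin{lem}\label{key}
Under \eqref{hyp} we have
\begin{gather}
\|\omega w\|_{X^b}\ls\lambda,\qquad\|v\|_\cB\ls\beta,\label{k1}\\
\|J(nU)\|_0\ls\lambda\beta,\qquad\|J\Delta P^\perp v\|_0\ls\|JP^\perp F\|_0\ls\lambda\Gamma,\label{k2}\\
\delta\|\omega(1-\chi)(nU)\|_{X^{-b'}}\ls\vartheta\lambda^2+N^{-1/5}\lambda,\label{k3}\\
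\|\omega P^\perp U\|_{X^b}\ls N^{0.27}\lambda,\qquad\|\omega U\|_{X^b}\ls N^{1.26}.\label{k4}
\end{gather}
\end{lem}

\begin{proof}
The numbers $A=A(\psi)=\|\omega w\|_{X^b}$ and $B=\|v\|_\cB$ are finite because $u$ is smooth. Choose a real $\theta\in C_0^\infty(-3,3)$ equal to $1$ on $[-2,2]$, so that $nU=(\theta_an)U$. Define $\nu$ by
\[
\hat\nu=|\wh{\theta_an}|+|\wh{\theta_a\Im n_+}|+|\wh{(\theta')_an}|+|\wh{\theta_ah}| .
\]
From \eqref{hyp}, item 2 of Proposition \ref{facts}, and \eqref{nt} we get
\begin{equation}\label{nu}
\|J\nu\|_{Y^b}\ls\lambda,\qquad|\tau|\,|\wh{\theta_an}|\le\max(|\xi|,\delta^{-1})\,\hat\nu\le\frac{\kappa}{\delta N}\,\hat\nu .
\end{equation}

{\it Step 1. Low time frequencies.} Lemma \ref{prod} and $\|P^\perp\tilde U\|_0\ls\lambda/N$ give
\begin{equation}\label{F}
\|J(nU)\|_0\ls\lambda(A+B),\qquad\|J\Delta P^\perp v\|_0\ls\|JP^\perp F\|_0\ls\lambda(A+B)+\frac\lambda{\delta N}.
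\end{equation}
Here we used that $|\sigma|\sim|\xi|^2$ on the Fourier support of $P^\perp v$.

For $M\in2^{\mathbb Z}$ with $M\le N$, let $v_M$ be the part of $v^*$ with $M/2<|\xi|\le M$. Then
\[
\|v_M\|_0\ls\min(1,\lambda/M),\qquad\|(D+\Delta)v_M\|_0\ls\lambda(A+B)+\frac\lambda{\delta M}.
\]
Bernstein's inequality and \eqref{L2L4} imply
\[
\delta^{-1/2}\|v_M\|_{L^2_tL^\infty_x}\ls\min\Big\{M,\ \lambda,\ \lambda\Big(\frac{A+B}M+\frac1{\delta M^2}\Big)^{1/4}\Big\}.
\]
Use the first bound for $M\le\lambda$, the third for $M\ge\lambda+A+B+\delta^{-1/2}$, and the second in between. Together with \eqref{Bhigh} and \eqref{F} this yields
\begin{align*}
B&\ls\lambda\log\Big(2+\frac{A+B+\delta^{-1/2}}\lambda\Big)+N^{-1/4}(A+B)\\
&\ls\beta+\lambda^{1/2}(A+B)^{1/2}+N^{-1/4}(A+B).
\end{align*}
Hence
\begin{equation}\label{BA}
B\ls\beta+A .
\end{equation}

{\it Step 2. Transfer to high time frequencies.} We show that
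\begin{equation}\label{transfer}
\delta\|\omega(1-\chi)(nU)\|_{X^{-b'}}\ls\vartheta\lambda A+N^{-1+3\eta}\lambda B .
\end{equation}
Since $(1-\chi)|\hat v|\le|\hat w|$ and $\chi$ has Lipschitz constant $O(N^{-2})$,
\[
(1-\chi(\tau_2))|\hat U(\zeta_1)|\ls1_{|\tau_2|\ge N^2/4}\,|\hat w(\zeta_1)|+\min(1,|\tau_0|/N^2)\,|\hat v(\zeta_1)| .
\]
The first term contributes $\vartheta\lambda A$, by \eqref{estS} with $s=\frac14$. For the second term, by \eqref{prodv}, it suffices to prove for $|\tau_1|\le N^2/2$ that
\begin{equation}\label{symb}
\delta\omega_2\la\delta\sigma_2\ra^{-b'}\min(1,|\tau_0|/N^2)\,|\wh{\theta_an}(\zeta_0)|\ls N^{-1+3\eta}J_2\Big(1+\frac{\kappa_0}{\kappa_2}\Big)\hat\nu(\zeta_0).
\end{equation}

Case 1. $\kappa_2^2\le4\max(N^2,|\tau_0|)$. The minimum is at most $4|\tau_0|\kappa_2^{-2}$. By \eqref{nu} the left side of \eqref{symb} is $\ls N^{-1}(\omega_2/\kappa_2)(\kappa_0/\kappa_2)\hat\nu$. This suffices because $\omega/\kappa=(N/\kappa)^{3/4}\le J$.

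Case 2. $\kappa_2^2>4\max(N^2,|\tau_0|)$. Now $|\sigma_2|\sim\kappa_2^2$. Put $r=\kappa_2/N$ and $d=\delta N^2\in[1,N]$. By \eqref{nu} and \eqref{J},
\[
\min(1,|\tau_0|/N^2)|\wh{\theta_an}|\le\min(1,r/d)\Big(1+\frac{\kappa_0}{\kappa_2}\Big)\hat\nu,\qquad J_2^{-1}\le\max(1,r^{1/2}d^{-1/4}).
\]
So we have to bound
\[
N^{-1}d\,r^{1/4}(dr^2)^{-b'}\min(1,r/d)\max(1,r^{1/2}d^{-1/4}).
\]
This increases for $r\le d$ and decreases for $r\ge d$. At $r=d$ it equals $N^{-1}d^{3\eta}\le N^{-1+3\eta}$. Thus \eqref{symb} and \eqref{transfer} hold.

{\it Step 3. High time frequencies.} We have $\sigma\hat w=(1-\chi)\hat F$. If $\chi(\tau)\ne1$ and $|\sigma|\le\delta^{-1}$, then $|\xi|\ge N/4$, so that $\omega\sim m$. With $\tilde w=(1-\chi)\tilde U$ it follows that
\[
A\ls\lambda+\delta\|\omega(1-\chi)(nU)\|_{X^{-b'}}+\|\omega\tilde w\|_{X^{-b'}} .
\]
In the last term the frequencies $|\xi|\ge N/4$ contribute $O(\lambda)$. For the other frequencies $|\sigma|\gtrsim N^2$, so they contribute at most
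\[
C(\delta N^2)^{-b'}N\|\tilde w\|_0\ls N^{-1/11}\min(N,A(\psi')).
\]
We insert \eqref{transfer} and \eqref{BA}. Since $\vartheta\lambda\ls\varepsilon$ and $N^{-1+3\eta}\lambda\le N^{-0.22}$, the terms containing $A$ are absorbed, and
\[
A(\psi)\ls\lambda+N^{-1/11}\min(N,A(\psi')).
\]
Applying this to $\psi^{(10)},\psi^{(9)},\dots,\psi$ in turn gives $A(\psi)\ls\lambda$. Now \eqref{k1}--\eqref{k3} follow from \eqref{F}--\eqref{transfer}.

{\it Step 4. Proof of \eqref{k4}.} For $|\xi|>N$ we have $\omega(\delta|\xi|^2)^b|\xi|^{-2}J^{-1}\le N^{-1}(\delta N^2)^b$. Therefore
\[
\|\omega P^\perp v\|_{X^b}\ls N^{-1}(\delta N^2)^b\lambda\Gamma\ls(N^{b-1}\beta+1)\lambda\ls N^{0.27}\lambda .
\]
With \eqref{k1} this proves the first bound. Since $\|PU\|_0\ls1$, interpolation between $X^0$ and $X^1$ gives
\[
\|\omega PU\|_{X^b}\ls N(1+\delta\|PF\|_0)^b\ls N(1+\delta\lambda\beta)^b\ls N^{1.26}.
\]
The second bound follows because $N^{0.27}\lambda\le N^{1.26}$.
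\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{short}]
Take $\psi=1$ on $[-1,1]$. We claim that for both values of $\delta$
\begin{equation}\label{waveforce}
\delta\|\Lambda|U|^2+i\psi_ah\|_{Y_+^{-b'}}\ls N^{-1/5}\lambda .
\end{equation}
The term with $h$ is $O(\lambda/N)$. Since $\|Pu(t)\|_{L^\infty}\ls\lambda\log N$ on $I_a$, we have
\[
\delta\|\Lambda|PU|^2\|_0\ls\delta\lambda^2\log N\ls N^{-1/5}\lambda.
\]
The other terms contain a factor $P^\perp U$. By \eqref{estW} and \eqref{k4} they are $\ls N^{-7/4}N^{1.26}N^{0.27}\lambda=N^{-0.22}\lambda$. This proves \eqref{waveforce}. With $\delta=\delta_1$, item 1 of Proposition \ref{facts} gives the second assertion.

Now let $\delta=\delta_0$. On the support of $\chi$ we have $\omega\la\delta\sigma\ra^{-b'}\ls NJ$. Hence \eqref{k2} and \eqref{k3} give
\[
\delta\|\omega(nU)\|_{X^{-b'}}\ls\delta N\lambda\beta+\vartheta\lambda^2+N^{-1/5}\lambda\ls N^{-1/20}\lambda\log N .
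\]
The free evolutions preserve $\mu_N$. So this estimate, \eqref{waveforce} and item 1 of Proposition \ref{facts} prove the first assertion.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{diff}]
Let $U=\phi_au$ and $\tilde q=q(\tau,|\xi|^2)$. Then $(f(D)-m^2)U=\tilde qF$. Since $\la\tilde U,PU\ra$ is real, we have $\Re\la PF,U\ra=\Re\la nU,PU\ra$. Therefore
\[
\delta E_\delta(a)-\int\phi_a^2H_N\,dt=\Re\la(\tilde q-P)F,U\ra+\Re\la nP^\perp U,PU\ra .
\]
By \eqref{q} and \eqref{J} we have $|\tilde q-P|\ls J1_S$, where $S=\{|\xi|>N\}\cup\{|\tau|>N^2\}$. From \eqref{hyp}, and from \eqref{k1} for $\phi$ and $\phi'$, we get $\|1_SU\|_0+\|1_S\tilde U\|_0\ls\lambda/N$. With \eqref{k2} this gives
\[
\delta^{-1}|\la(\tilde q-P)F,U\ra|\ls\lambda^2\Gamma/N\ls N^{-1/5}\lambda^2 .
\]
For the second term we use $\|PU\|_0\ls1$, Lemma \ref{prod}, \eqref{Bhigh} and Lemma \ref{key}:
\begin{align*}
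\delta^{-1}|\la nP^\perp U,PU\ra|&\ls\|J(nP^\perp w)\|_0+\|J(nP^\perp v)\|_0\\
&\ls(\delta N^2)^{-1/2}\lambda^2+\lambda^2\Gamma/N\ls N^{-1/10}\lambda^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{acl}]
Again let $U=\phi_au$. We have $\partial_aU=i(F-nU)$, and $\la F,f(D)U\ra$ is real. Hence
\[
\frac d{da}\la f(D)U,U\ra=2\Im\la nU,f(D)U\ra .
\]
With $\mathcal F_t$ denoting the Fourier transform in time, put
\[
\rho(t,x)=\frac1{2\pi}\iint q(\tau_1,\tau_2)e^{-it(\tau_1-\tau_2)}\mathcal F_tU(\tau_1,x)\overline{\mathcal F_tU(\tau_2,x)}\,d\tau_1d\tau_2 .
\]
Then $\partial_t\rho=-2\Im(U\overline{f(D)U})$, which vanishes for $|t-a|\ge\delta$. By the Riemann--Lebesgue lemma $\rho\to0$ as $t\to\pm\infty$. So $\rho$ itself vanishes for $|t-a|\ge\delta$, and the derivative above equals $\iint n_t\rho$. On the other hand, \eqref{Z1} gives
\[
\frac d{dt}\frac12\|Jn_+\|_{L^2}^2=-\int(J^2\Lambda\Im n_+)|u|^2dx+\int hn\,dx .
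\]
Choose a real $\psi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $p=\psi_a^2\Im n_+$. Then $\|Jp\|_{Y^b}\ls\lambda$, and by \eqref{nt}
\begin{equation}\label{identity}
\delta E_\delta'(a)=\iint\big((\Lambda p)\rho-(J^2\Lambda p)|U|^2\big)+\iint h\,(\psi_a\rho+\phi_a^2n).
\end{equation}
Since $q$ is bounded and $\|\wh{\psi_ah}\|_{L^1}\ls\|h\|_{L^2}$, the last integral is $O(\delta\lambda\|h\|_{L^2})$. It remains to estimate
\[
\mathcal M=\delta^{-1}\int_*|q(\tau_1,\tau_2)-J_0^2|\,|\xi_0|\,|\hat p(\zeta_0)\hat U(\zeta_1)\hat U(\zeta_2)| .
\]
The integrand is symmetric in $\zeta_1,\zeta_2$ because $p$ is real. Let
\[
\tm=\max(|\tau_1|,|\tau_2|),\qquad\xm=\max(|\xi_1|,|\xi_2|)\ge|\xi_0|/2.
\]

Case 1. $\xm>K/2$ and $2\tm\le\xm^2$.

We may assume $|\xi_2|=\xm$. Then $|\sigma_2|\sim|\xi_2|^2$, so by \eqref{J}
\[
|\xi_0||\hat U(\zeta_2)|\ls|\xi_2|^{-1}|\hat F(\zeta_2)|\ls K^{-1}J_2^2|\hat F(\zeta_2)| .
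\]
By Lemmas \ref{prod} and \ref{key} the contribution to $\mathcal M$ is
\[
\ls K^{-1}\|J(p^*U^*)\|_0\|JP^\perp F\|_0\ls N^{-3/2}\lambda^2\beta\Gamma .
\]

From now on we exclude Case 1. Then either $\xm\le K/2$, so that $J_0=1$, or $2\tm>\xm^2>K^2/4$. In both situations \eqref{q} and \eqref{J} show that
\[
|q(\tau_1,\tau_2)-J_0^2|\ls J_0\,1_{\tm>N^2}.
\]
We may therefore assume $\tm>N^2$.

\medskip
Case 2. $|\tau_1|,|\tau_2|\ge N^2/2$.

Both factors $\hat U$ equal $\hat w$. By \eqref{estW} and \eqref{k1} the contribution is $\ls\delta^{-3/4}N^{-3/2}\lambda^3$.

\medskip
In the remaining region we have $|\tau_0|\ge\tm/2$ and $|\xi_0|\le\max(K,\sqrt{8\tm})\le|\tau_0|/2$. Thus $\pm\zeta_0$ is far from the cone. We evaluate the Fourier transform of
\[
(D-\Lambda)(\psi_a^2n_+)=\Lambda|\psi_au|^2+i\psi_a^2h+i\partial_t(\psi_a^2)n_+
\]
at $\pm\zeta_0$ and obtain
\begin{equation}\label{Zb}
J_0|\xi_0||\hat p(\zeta_0)|\ls\frac{\kappa_0^2}{\tm}\hat Z(\zeta_0),\qquad
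\|Z\|_0\ls\big\||\psi_au|^2\big\|_0+\frac\lambda{\delta N}\ls\frac\lambda{\delta N},
\end{equation}
with an even function $\hat Z\ge0$. For the last inequality we used $\||\psi_aPu|^2\|_0\ls\lambda$, which follows from \eqref{GN}, and
\[
\big\||\psi_aP^\perp u|^2\big\|_0\ls\delta^{-1/2}(N^{-0.73}\lambda)^2\ls\frac{\lambda}{\delta N},
\]
which follows from \eqref{k4} and the Strichartz estimate. We divide this region into two parts.

\medskip
Case 3. $\xm^2<2\tm$.

Then $\kappa_0^2\ls\tm$. We may assume $|\tau_2|=\tm$, so that $\hat U(\zeta_2)=\hat w(\zeta_2)$. By \eqref{k1},
\[
\|U^*w^*\|_0\ls\|v\|_\cB\|w\|_{X^b}+\delta^{-1/2}\|w\|_{X^b}^2\ls\beta\lambda/N .
\]
By \eqref{Zb} the contribution is $\ls(\delta N)^{-1}N^{-1}\lambda^2\beta$.

\medskip
Case 4. $2\tm\le\xm^2\le K^2/4$.

We may assume $|\xi_2|=\xm$. Then $N<|\xi_2|\le K$ and $\kappa_0^2|\hat U(\zeta_2)|\ls J_2|\hat F(\zeta_2)|$. By \eqref{Zb} and Young's inequality the contribution is
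\[
\ls N^{-2}\|Z\|_0\|JP^\perp F\|_0\|1_{|\xi|\le K}\hat U\|_{L^1}.
\]
Bernstein's inequality in $t$ gives
\[
\|\hat v\|_{L^1}\sim v^*(0,0)\ls N\|v^*\|_{L^2_tL^\infty_x}\ls N^{1/2}\beta,
\]
and Cauchy--Schwarz gives
\[
\|1_{|\xi|\le K}\hat w\|_{L^1}\ls\|\omega^{-1}\|_{L^2(|\xi|\le K)}\|\omega w\|_{X^b}\ls N^{3/8}\lambda .
\]
So the contribution is $\ls(\delta N)^{-1}N^{-3/2}\lambda^2\beta\Gamma$.

\medskip
Adding the four cases, we arrive at
\[
\mathcal M\ls\delta^{-3/4}N^{-3/2}\lambda^3+(\delta N)^{-1}\lambda^2\beta\,(N^{-1}+N^{-3/2}\Gamma).
\]
For $\delta=\delta_1$ we have $\Gamma\ls\beta\ls\lambda\log N$ and $\beta^2\ls\lambda^2+\lambda N^{1/2}\ls\lambda N^{3/4}$. Hence $\mathcal M\ls N^{-3/4}\lambda^3$. For $\delta=\delta_0$ the bounds $\lambda\le N^{3/4}$ and $\Gamma\ls N^{4/5}$ give
\[
\mathcal M\ls(N^{3/5}+N^{17/20}\log N)\lambda^2\ls N^{9/10}\lambda^2.
\]
Together with \eqref{identity} and $\|h\|_{L^2}\le\lambda$, this proves both assertions.
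\end{proof}

\section{Proof of Theorem \ref{main}}

We now write $m_N$ and $J_N$ for $m$ and $J$. Constants may depend on $\gamma$. We begin with a bound for smooth solutions.

\begin{prop}\label{apriori}
For every $\gamma<1$ there are $C_0,\varepsilon_0>0$ with the following property. Let $(u,n_+)$ be a smooth solution as in Section 3, let $T\ge1$, and put
\[
\alpha_N=1+\mu_N(0)+T\|h\|_{L^2}.
\]
If $T\alpha_N\le\varepsilon_0N^{3/4}$ for all dyadic $N\ge N_0$, then $\sup_{|t|\le T}\mu_N(t)\le C_0\alpha_N$ for all these $N$.
\end{prop}

\begin{proof}
The assumption forces $N\ge\varepsilon_0^{-4/3}$, so that $T_N=2T-8/N\ge T$. We prove by downward induction on $N$ that
\begin{equation}\label{ind}
\mu_N(a)+\|J_Nn_+\|_{Y^b_{+,1/N}[a-1/N,a+1/N]}\le C_0\alpha_N\qquad\text{for }|a|\le T_N .
\end{equation}

To start the induction, let $\mu_\infty^2=\|\nabla u\|_{L^2}^2+\|n_+\|_{L^2}^2$. By \eqref{GN} and \eqref{H} we have $H\sim\mu_\infty^2$ and $|H'|\ls\|h\|_{L^2}(1+H)^{1/2}$. Thus
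\[
\mu_N(t)\le\mu_\infty(t)\ls1+\mu_\infty(0)+T\|h\|_{L^2}\qquad\text{for }|t|\le2T .
\]
As $N\to\infty$ we have $\mu_N(0)\to\mu_\infty(0)$. By item 1 of Proposition \ref{facts} and the smoothness of $u$, the second term in \eqref{ind} is $\ls\mu_\infty(a)+o(1)$, uniformly in $|a|\le 2T$. So if $C_0$ exceeds a constant independent of the solution, \eqref{ind} holds for all $N$ beyond some threshold. This threshold may depend on the solution.

Now assume \eqref{ind} for $2N$, where $N\ge N_0$. We have
\[
m_N\le m_{2N}\le2m_N,\qquad J_N\le J_{2N}\le2J_N,\qquad T_{2N}=T_N+4/N .
\]
By item 2 of Proposition \ref{facts}, the hypothesis \eqref{hyp} therefore holds for all $|a|\le T_N+1/N$ with
\[
\lambda=C_1C_0\alpha_N,
\]
provided $C_1C_0\varepsilon_0\le\varepsilon$. Here $C_1$, like all constants below, is independent of $C_0$ and $\varepsilon_0$.

Write $x\approx y$ if $|x|\ls|y|+N^{-1/25}\lambda^2$ and $|y|\ls|x|+N^{-1/25}\lambda^2$. Propositions \ref{short} and \ref{diff}, together with \eqref{coer}, give
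\[
E_{\delta_0}(a)\approx\mu_N(a)^2\qquad\text{for }|a|\le T_N+1/N .
\]
If $|a|\le T_N$ and $|t-a|\le\delta_1$, Proposition \ref{acl} gives $|E_{\delta_0}(t)-E_{\delta_0}(a)|\ls N^{-1/10}\lambda^2$. Hence $\mu_N(t)^2\approx\mu_N(a)^2$. Using Proposition \ref{diff} and \eqref{coer} again, we find
\[
E_{\delta_1}(a)\approx\mu_N(a)^2\qquad\text{for }|a|\le T_N .
\]
We integrate the bound for $E_{\delta_1}'$ from $0$ to $a$ and apply the second part of Proposition \ref{short}. The square of the left side of \eqref{ind} is then at most
\[
C_2\Big(\alpha_N^2+\alpha_N\lambda+(N^{-1/25}+TN^{-3/4}\lambda)\lambda^2\Big).
\]
First choose $C_0$ so large that $C_2(1+C_1C_0)\le\frac12C_0^2$. Since
\[
N^{-1/25}+TN^{-3/4}\lambda\le\varepsilon_0^{4/75}+C_1C_0\varepsilon_0,
\]
we can then choose $\varepsilon_0$ so small that the last term contributes at most $\frac12C_0^2\alpha_N^2$. This proves \eqref{ind}.
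\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $T\ge1$, and define $\alpha_N$ from the given data. We have
\[
N^{-3/4}m_N\le|\xi|^{1/4},\qquad N^{-3/4}J_N\ls N^{-3/4-3l/2}\la\xi\ra^l\le\la\xi\ra^l,
\]
and both left sides tend to $0$ pointwise as $N\to\infty$. By dominated convergence, $N^{-3/4}\alpha_N\to0$. Choose $N_0$ such that $T\alpha_N\le\varepsilon_0N^{3/4}$ for all $N\ge N_0$.

Restrict the Fourier transforms of $u_0,n_0,p_0,h$ to $1/j\le|\xi|\le j$. The resulting data lie in $H^\infty$, have finite energy, and have no larger mass than $u_0$. By \cite{AA,BC} they generate global smooth solutions $(u^j,n_+^j)$ of \eqref{Z1}. The truncation does not increase $\alpha_N$. Proposition \ref{apriori} with $N=N_0$ and conservation of mass therefore bound $(u^j,n_+^j)$ in $C([-T,T],H^{1/4}\times H^l)$, uniformly in $j$.

Consequently Proposition \ref{LWP} can be applied on all of $[-T,T]$ with steps of one fixed length. Step by step, $(u^j,n^j_+)$ converges in $X^{s,b}\times Y^{l,b}$ to a solution with the given data. Uniqueness and continuous dependence follow from the same proposition, and \eqref{nt} gives $n_t\in Y^{l-1,b}$. In the limit we also obtain
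\begin{equation}\label{final}
\sup_{|t|\le T}\mu_N(t)\le C_0\alpha_N\qquad\text{for all dyadic }N\ge N_0 .
\end{equation}

Finally let $h=0$ and $\frac14<s<1+\frac32l$. Constants may now depend on the data. We have $\|m_Nu_0\|_{L^2}\ls N^{1-s}$ and $\|J_Nn_+(0)\|_{L^2}\ls N^{-3l/2}$. Hence $\alpha_N\ls N^{1-s}$, and we may take $N_0\sim T^{1/(s-1/4)}$. Moreover
\[
\sum_NN^{2s-2}m_N(\xi)^2\ls|\xi|^{2s},\qquad\sum_NN^{2s-2-3l}<\infty,
\]
so that $\sum_NN^{2s-2}\alpha_N^2\ls1$. For $|t|\le T$, \eqref{final} now gives
\[
\|u(t)\|_{H^s}^2+\|n_+(t)\|_{H^l}^2\ls1+\mu_{N_0}(t)^2+\sum_{N\ge N_0}N^{2s-2}\mu_N(t)^2\ls N_0^{2(1-s)} .
\]
This is \eqref{growth}.
\end{proof}

\end{document}
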